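\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[cmtip,all]{xy}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Links on the boundary]{Links on the boundary: arbitrary open surfaces and affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dubouloz and Lamy factorized the isomorphisms between open surfaces with an irreducible dlt boundary into links that modify only the boundary. We extend their theorem to log canonical boundaries with any number $r$ of components, using at most $r+1$ components along the way. We then show that dimension two is the limit of such a statement. For every $n\ge 3$, some automorphisms of $\C^n$ have no factorization into links with log canonical singularities, and no bound on the number of components of a log canonical boundary suffices to factorize all automorphisms. In a family containing Nagata's automorphism we determine exactly which members can be factorized.
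\end{abstract}

\maketitle

\section*{Introduction}

Let $V$ be a smooth quasi-projective complex variety. A \emph{compactification} of $V$ is a normal projective variety $X$ containing $V$ as the complement of a reduced divisor $B_X$. It is called lc (log canonical) or dlt if the pair $(X,B_X)$ is so; we follow the terminology of \cite{KM}. We ask whether a birational map between compactifications which is an isomorphism on $V$ can be cut into elementary steps that leave $V$ untouched, while the boundary stays small and mildly singular.

The Sarkisov program \cite{Cor,HM} and its logarithmic versions \cite{BM,Miy} decompose birational maps between Mori fiber spaces, but their links need not respect $V$. Dubouloz and Lamy \cite[Theorem 1]{DL1}, \cite[Theorem 1]{DL2} found a remedy for surfaces, in which Mori fiber spaces are replaced by compactifications with irreducible boundary. They proved that any two dlt compactifications of this kind are joined by links, each of which extracts one boundary curve and contracts the other. They also observed that reducible boundaries cannot be handled with $K+B$ negative contractions. Our first result is that this obstacle disappears once $K+B$ trivial contractions and lc pairs are allowed.

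\begin{thm}\label{th:surf}
Let $f:V\to V'$ be an isomorphism of smooth quasi-projective surfaces, and let $S,S'$ be lc compactifications of $V,V'$ whose boundaries have the same number $r\ge1$ of irreducible components. Then $f:S\dashrightarrow S'$ is an isomorphism or a composition of links
\[\xymatrix@R=1pc{&Z_i\ar[dl]\ar[dr]\\ S_{i-1}&&S_i}\]
where the $S_i$ and the $Z_i$ are lc compactifications of $V$ with respectively $r$ and $r+1$ boundary components, and each arrow contracts a single boundary curve $C$, with $(K_{Z_i}+B_{Z_i})\cdot C\le0$.

If $r=1$ and $S,S'$ are dlt, then all the $S_i$ and $Z_i$ can be taken dlt, and all these inequalities strict.
\end{thm}

The last assertion is the theorem of Dubouloz and Lamy. If the two boundaries have different numbers of components, one first blows up general points of the smaller one. So the theorem applies to any two lc compactifications. The class of lc pairs is needed even when $S$ and $S'$ are smooth with normal crossing boundaries (\S\ref{ex:torus}).

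The aim behind \cite{BM,DL1,DL2} is a similar factorization for the automorphisms of $\C^3$, and the introductions of \cite{DL1,DL2} suggest that compactifications with irreducible boundary may be the right setting for it. We show that such a factorization does not exist. To make this independent of the precise shape of a link, we use very permissive definitions.

A \emph{model} of $V=\C^n$ is a normal projective variety $X$ with a birational map $V\dashrightarrow X$ that contracts no divisor. Its boundary $B_X$ is the sum of the prime divisors that do not come from $V$, and the model is lc if $(X,B_X)$ is. Compactifications are models, and so are their small modifications. A \emph{chain} is a sequence of models $X_0,\dots,X_l$ such that each map $X_{i-1}\dashrightarrow X_i$ factors as $X_{i-1}\to Y_i\leftarrow X_i$, through birational morphisms to a normal projective variety $Y_i$. This covers extractions, divisorial contractions, flips, flops and antiflips. A chain is a \emph{link} if $B_{X_0}$ and $B_{X_l}$ are irreducible and every component of every $B_{X_i}$ is the strict transform of one of these two. Finally, a chain \emph{factorizes} $f\in\Aut(V)$ if it goes from the standard embedding $\iota:V\to\CP^n$ to the embedding $\iota\circ f$.

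Take coordinates $x,y,z=(z_1,\dots,z_{n-2})$ on $\C^n$. For a nonzero $q\in\C[z]$ put
\[\Delta=qx+y^2,\qquad f_q=(x-2y\Delta-q\Delta^2,\ y+q\Delta,\ z).\]
The map $f_q$ preserves $\Delta$. It is an automorphism, whose inverse is obtained by changing $\Delta$ to $-\Delta$ in the formula.

\begin{thm}\label{th:high}
Let $n\ge3$, $N\ge1$ and $q=\prod_{i=1}^{n-2}\prod_{j=0}^{N-1}(z_i-j)^3$.
\begin{enumerate}
\item Every chain of lc models that factorizes $f_q$ contains a model with more than $N$ boundary components.
\item If $N\ge2$, then $f_q$ is not factorized by any sequence of links in which each model $X$ carries an effective $\Q$-divisor $\Theta$ with $(X,\Theta)$ lc.
\end{enumerate}
\end{thm}

In (2) the divisor $\Theta$ need not be related to the boundary. For instance, links between terminal or klt varieties are excluded, however singular their boundaries may be. In dimension three the obstruction is sharp within this family.

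\begin{thm}\label{th:sharp}
Let $n=3$ and $0\ne q\in\C[z]$. Then $f_q$ is factorized by a sequence of links of lc models if and only if $\deg q\le2$. In that case the models can be taken to be compactifications.
\end{thm}

For $q=z$ we get Nagata's automorphism. It therefore has a factorization, although it is wild \cite{SU}.

Let us mention the closest earlier work besides \cite{DL1,DL2}. Polyakova \cite{Pol} obtained general factorization results in categories of log terminal surface pairs; we know them through the account in \cite{DL2}. Flenner, Kaliman and Zaidenberg \cite{FKZ} relate normal crossing boundaries in standard form by elementary transformations. In dimension three, the introduction of \cite{DL2} reports examples, due to Lamy, for which the usual Sarkisov algorithm does not respect $\C^3$. Theorem \ref{th:high} concerns all possible algorithms.

Theorems \ref{th:surf} and \ref{th:high} are proved in Sections \ref{sec:surf} and \ref{sec:high}, which are independent. Section \ref{sec:comments} contains a construction of links and a consequence for $\Aut(\C^n)$. Theorem \ref{th:sharp} is proved among the examples of Section \ref{sec:ex}.

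\section{The factorization algorithm}\label{sec:surf}

\subsection{Log canonical compactifications}\label{ss:lc}
In this section $V$ is a smooth quasi-projective surface. Maps between compactifications always extend the identity of $V$, and we identify two compactifications when this map is an isomorphism. We recall some facts from \cite[\S4.1]{KM}.

An lc compactification is a klt, hence $\Q$-factorial, surface, since its singular points lie on the reduced boundary. On a dlt compactification $W$ the boundary components are smooth, and they meet only in normal crossings at smooth points of $W$. If a component $C$ meets the others in $\nu(C)$ points, adjunction gives
\begin{equation}\label{eq:adj}
(K_W+B_W)\cdot C=2g(C)-2+\nu(C)+\sum_p\Big(1-\frac1{m_p}\Big),
\end{equation}
where $p$ runs over the singular points of $W$ on $C$ and $m_p\ge2$.

Let $\sigma:W\to S$ be a morphism between lc compactifications. Its fibers are connected, so each exceptional curve meets another component of $B_W$. We have $K_W+B_W=\sigma^*(K_S+B_S)+R$ with $R$ effective and exceptional, and $\sigma$ is \emph{crepant} if $R=0$. We call $\sigma$ an \emph{elementary contraction} if it contracts exactly one curve $C$. In that case $(K_W+B_W)\cdot C\le0$. Conversely:

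\begin{lem}\label{lem:contract}
Let $C$ be a boundary component of an lc compactification $W$. Suppose that $C^2<0$, that $(K_W+B_W)\cdot C\le0$, and that $C$ meets another boundary component. Then there is an elementary contraction $W\to W_1$ of $C$. If $W$ is dlt and $(K_W+B_W)\cdot C<0$, then $W_1$ is dlt.
\end{lem}

\begin{proof}
For small $\epsilon>0$ put $\Theta=(1-\epsilon)\big(C+\frac12(B_W-C)\big)$. The pair $(W,\Theta)$ is klt and $(K_W+\Theta)\cdot C<0$. As $C^2<0$, the contraction theorem \cite[Theorem 3.7]{KM} contracts exactly $C$, onto a $\Q$-factorial projective surface $W_1$. The image of $C$ lies on another boundary curve, so $W_1$ is a compactification. The difference between $K_W+B_W$ and the pull-back of $K_{W_1}+B_{W_1}$ is a nonnegative multiple of $C$, so $W_1$ is lc. The last assertion is \cite[Corollary 3.44]{KM}.
\end{proof}

It follows that the fiber of $\sigma:W\to S$ over a point $p$ can be contracted in two stages. As long as $R$ has a component over $p$, negative definiteness provides a $K+B$ negative curve in the fiber, and we contract it. This \emph{first stage} preserves the dlt property. The curves that remain are $K+B$ trivial, and in the \emph{second stage} we contract them in any order we like.

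\subsection{Proof of Theorem \ref{th:surf}}
We use $f$ to view $S'$ as a compactification of $V$. In this section a link is the inverse of an elementary contraction followed by an elementary contraction. We say that $S$ \emph{reduces} to $S_1$ if $S_1$ is obtained from $S$ by links and elementary contractions. We first show that $S$ and $S'$ reduce to a common compactification; for this their numbers of components need not agree. Step 1 adapts the argument of \cite{DL1}.

\subsubsection*{Step 1: reduction to the crepant case}
Choose a dlt compactification $W$ with morphisms $\sigma:W\to S$ and $\sigma':W\to S'$, for instance a common log resolution. Suppose that one of them, say $\sigma'$, is not crepant. Then it contracts a $K+B$ negative curve $E$. By \eqref{eq:adj}, $E$ meets exactly one other boundary component $F$. Contracting $E$ gives a dlt compactification $W_1$ that dominates $S'$. If $\sigma$ also contracts $E$, we replace $W$ by $W_1$.

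Suppose that $\sigma$ does not contract $E$. We claim that contracting all the $\sigma$-exceptional curves other than $F$ gives an lc compactification $Z$. If $F$ is not $\sigma$-exceptional, then $Z=S$. Otherwise, start contracting the fiber over $p=\sigma(F)$ as in \S\ref{ss:lc}. If $F$ survives the first stage, keep it for the end of the second. If the first stage calls for the contraction of $F$, then at that moment $\nu(F)=1$ by \eqref{eq:adj}. Since $F$ meets $E$, it then meets no other exceptional curve, so it is the whole fiber. In both cases $F$ is the last curve to be contracted over $p$. We stop just before this, contract all the other fibers, and obtain $Z$.

The curves contracted by $W\to Z$ are disjoint from $E$. So Lemma \ref{lem:contract} applies to $E$ on $Z$ and gives $Z\to S_1$. Thus $S$ reduces to $S_1$, and $W_1$ dominates both $S_1$ and $S'$. By induction on the Picard number of $W$, we may assume that $\sigma$ and $\sigma'$ are both crepant.

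If $S$ is dlt with irreducible boundary, then $(S,B_S)$ is plt, so every exceptional curve over $S$ appears in $R$ and the second stage is always empty. In the construction above, $F$ is then $\sigma$-exceptional, $Z$ and $S_1$ are dlt, $B_{S_1}$ is irreducible, and both contractions from $Z$ are $K+B$ negative. Moreover a crepant morphism to such a surface is an isomorphism. So Step 1 alone proves the last assertion of the theorem.

\subsubsection*{Step 2: the crepant case}
Call a set $\Sigma$ of components of $B_W$ \emph{good} if it meets every connected component of $B_W$, and if the components outside $\Sigma$ are $K+B$ trivial and have a negative definite intersection matrix. By Lemma \ref{lem:contract} they can then be contracted one after the other, which gives an lc compactification $S_\Sigma$. Adding a curve $F$ to a good set $\Sigma$ gives a good set, and $S_{\Sigma\cup\{F\}}\to S_\Sigma$ is an elementary contraction.

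We have $S=S_\Sigma$ and $S'=S_{\Sigma'}$ for two good sets, and we argue by induction on the size of their symmetric difference. Suppose $\Sigma\neq\Sigma'$. In the union of the components outside $\Sigma\cap\Sigma'$, choose a connected component $\Gamma$ containing an element of $\Sigma\cup\Sigma'$. Every curve of $\Gamma$ is $K+B$ trivial, hence has $\nu\le2$. So $\Gamma$ is a chain or a cycle of curves.

Suppose that $\Gamma$ is a chain, and order it from one end. By symmetry we may assume that its first element $E$ lying in $\Sigma\cup\Sigma'$ belongs to $\Sigma$.
\begin{itemize}
\item If $\Gamma$ contains no element of $\Sigma'$, then it is negative definite and meets a curve of $\Sigma\cap\Sigma'$. Hence $\Sigma\setminus\{E\}$ is good.
\item Otherwise, let $F$ be its first element in $\Sigma'$, and put $\Sigma_1=(\Sigma\cup\{F\})\setminus\{E\}$. Among the curves outside $\Sigma_1$, the connected component of $E$ lies in the part of $\Gamma$ preceding $F$, so it is contracted by $\sigma'$. The other connected components are contracted by $\sigma$. Hence $\Sigma_1$ is good.
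\end{itemize}
So a contraction or a link decreases the symmetric difference.

Suppose that $\Gamma$ is a cycle. By \eqref{eq:adj} it is a connected component of $B_W$, made of rational curves in the smooth locus of $W$. We may assume that it contains at least as many elements of $\Sigma$ as of $\Sigma'$. The set $\Sigma_1$ that agrees with $\Sigma'$ on $\Gamma$ and with $\Sigma$ elsewhere is good. Add curves of $\Gamma$ to it to get a set $\Sigma_2$ of the same size as $\Sigma$. By Lemma \ref{lem:cycle} below, $S_\Sigma$ and $S_{\Sigma_2}$ are joined by links. So $S_\Sigma$ reduces to $S_{\Sigma_1}$, and the symmetric difference decreases again.

\subsubsection*{Step 3: keeping $r$ components}
We now have lc compactifications $S=T_0,\dots,T_l=S'$ with at most $r+1$ boundary components, consecutive ones being related by an elementary contraction in one direction or the other. Suppose that the least number of components is $r_0<r$, attained at $T_j$. Then we have $T_{j-1}\to T_j\leftarrow T_{j+1}$. Blow up these three surfaces at a general point of $B_{T_j}$, and replace this part of the sequence by
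\[T_{j-1}\leftarrow\tilde T_{j-1}\to\tilde T_j\leftarrow\tilde T_{j+1}\to T_{j+1}.\]
The new compactifications are lc, with $r_0+1$ or $r_0+2\le r+1$ components. After finitely many such replacements the number of components alternates between $r$ and $r+1$, as required. \qed

\begin{lem}\label{lem:cycle}
Let $\Gamma$ be a connected component of $B_W$ which is a cycle of rational curves in the smooth locus of $W$. If two good sets have the same size and agree outside $\Gamma$, then the associated compactifications are joined by links.
\end{lem}

\begin{proof}
We unroll the cycle into a fan, as in \cite[\S1]{GHK}. Blowing up a node of $\Gamma$ is crepant and keeps good sets good, so we may do it freely. Write $\Gamma=\bigcup C_i$, with indices in cyclic order modulo $s\ge3$. Define $e_i\in\Z^2$ for $i\in\Z$ by
\[e_0=(1,0),\qquad e_1=(0,1),\qquad e_{i-1}+e_{i+1}=-(C_i^2)\,e_i.\]
Then $\det(e_i,e_{i+1})=1$. Choose arguments $\alpha_i$ of the $e_i$ with $0<\alpha_{i+1}-\alpha_i<\pi$, and let $I$ be the open interval $\bigcup[\alpha_i,\alpha_{i+1}]$. There is $\Phi\in\mathrm{SL}_2(\Z)$ with $\Phi e_i=e_{i+s}$ for all $i$. Its action on directions lifts to an increasing homeomorphism $\mu$ of $\R$ that commutes with translation by $\pi$ and satisfies $\mu(\alpha_i)=\alpha_{i+s}$. In particular $\mu(I)=I$, and $\mu(\theta)>\theta$ on $I$. Blowing up $C_i\cap C_{i+1}$ inserts the vector $e_i+e_{i+1}$ and its translates. So the curves that can appear in the cycle correspond to the $\mu$-orbits of rational directions in $I$.

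For $i<j\le i+s$, the opposite of the intersection matrix of $C_{i+1},\dots,C_{j-1}$ has determinant $\det(e_i,e_j)$, because both numbers satisfy the same recursion in $j$. By Sylvester's criterion, this chain is negative definite if and only if $\alpha_j-\alpha_i<\pi$.

Fix the part of our sets outside $\Gamma$, and let $k\ge1$ be their number of elements in $\Gamma$. By the above, such good sets correspond, up to cyclic renumbering, to the tuples of rational directions in the open set
\[\Omega=\{(\theta_0,\dots,\theta_{k-1})\in I^k:\ 0<\theta_{i+1}-\theta_i<\pi\text{ for }0\le i<k\},\]
where $\theta_{i+k}=\mu(\theta_i)$. The coordinate $\theta_0$ maps $\Omega$ onto
\[U=\{\theta\in I:\ \mu(\theta)<\theta+k\pi\}.\]
The fibers are convex, and equal spacing gives a continuous section. So the part of $\Omega$ over any interval of $U$ is connected.

We claim that, after renumbering, our two tuples lie over one interval of $U$. This is clear if $U=I$. Otherwise, as $U\ne\emptyset$, there is $\alpha\in I$ with $\mu(\alpha)=\alpha+k\pi$. Then $I=\R$, and $\Phi$ preserves the line of direction $\alpha$. So $\mu-k\pi$ acts on $(\alpha,\alpha+\pi)$ as an increasing affine map in the coordinate $-\cot(\theta-\alpha)$. It follows that $U\cap[\alpha,\alpha+\pi)$ is an interval. Each sequence $(\theta_i)_{i\in\Z}$ has steps less than $\pi$, so it has a term in $[\alpha,\alpha+\pi)$, which we may call $\theta_0$. This proves the claim.

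The two tuples now lie in a connected open subset of $\R^k$, and rational directions are dense. So they are joined by a finite sequence of rational tuples of $\Omega$ in which one coordinate changes at a time. If $\Lambda\ne\Lambda'$ are consecutive good sets in this sequence, then $S_\Lambda\leftarrow S_{\Lambda\cup\Lambda'}\to S_{\Lambda'}$ is a link.
\end{proof}

\section{The obstruction in higher dimension}\label{sec:high}

Over the field $\C(z)$, the map $f_q$ is linear in the coordinates $y,\Delta$, and it moves the point $y=0$ of the line at infinity. Somewhere along a factorization, a linear system must therefore have exactly half of its intersection with this line at that point. We show that this gives an effective adjoint divisor on the general fiber of $z$, which a vanishing theorem extends to the whole variety. The extension has to vanish over the multiple factors of $q$, and this constrains the boundary.

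The first step is an estimate of Noether--Fano type, as in the birational proofs of Jung's theorem (see \cite[Chapter 13]{Mat}). The use of vanishing is modeled on the proof of the Koll\'ar--Shokurov connectedness theorem \cite[Theorem 5.48]{KM}.

\subsection{Balanced divisors}
In this section $V=\C^n$, $m=n-2\ge1$, and $q$ is a nonzero constant times a product of factors of the form $z_i-c$. This covers Theorems \ref{th:high} and \ref{th:sharp}.

On every normal variety birational to $V$, we take as canonical divisor the divisor of $\omega=dx\wedge dy\wedge dz_1\wedge\dots\wedge dz_m$. For a prime divisor $E$ on such a variety put
\[A(E)=1+\ord_E\omega,\qquad P(E)=\sum_{i=1}^m\max(0,-\ord_Ez_i).\]
If $D$ is a $\Q$-Cartier divisor on a projective variety birational to $V$, then $\ord_ED$ is the coefficient of $E$ in its pull-back. The log discrepancy of $E$ for a pair $(X,\Theta)$ is
\begin{equation}\label{eq:disc}
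a(E;X,\Theta)=A(E)-\ord_E(K_X+\Theta).
\end{equation}
Sections of a divisor $D$ are viewed as rational functions $u$ with $\dv u+D\ge0$. They are polynomials if $\ord_ED=0$ for all prime divisors $E$ of $V$.

Let $\kappa=\C(z)$, so that $\kappa[x,y]=\kappa[y,\Delta]$. We call $E$ \emph{horizontal} if $\ord_E$ vanishes on $\kappa^*$. Let $\delta$ be the total degree in $y,\Delta$ on $\kappa[y,\Delta]$. Then $-\delta=\ord_{E_\delta}$ for a horizontal divisor $E_\delta$, the line at infinity of the corresponding plane $\CP^2_\kappa$. Since $\omega=q^{-1}d\Delta\wedge dy\wedge dz_1\wedge\dots\wedge dz_m$, we have $A(E_\delta)=-2$.

A $\Q$-Cartier $\Q$-divisor $H$ on a model $X$ is \emph{balanced} if it is semiample, is supported on $B_X$, and satisfies
\[\ord_{E_\delta}H=2,\qquad A(E)+\ord_EH\ge0\ \text{ for every horizontal }E.\]

\begin{lem}\label{lem:wall}
In every chain that factorizes $f_q$, some model carries a balanced divisor.
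\end{lem}

\begin{proof}
For a nonzero $h\in\kappa[y,\Delta]$, let $\bar h$ be its homogeneous part of highest degree. Let $e(h)$ be the multiplicity of $y$ as a factor of $\bar h$, and put $\beta(h)=2e(h)-\delta(h)$. Then $\beta(hh')=\beta(h)+\beta(h')$.

Let the chain be $X_0,\dots,X_l$, and put $Y_0=X_0$ and $Y_{l+1}=X_l$. Thus $X_i$ dominates $Y_i$ and $Y_{i+1}$. Choose a very ample divisor $D_i$ on each $Y_i$, taking the hyperplane at infinity at both ends. As $\C[V]$ is factorial, after adding a principal divisor we may assume that $\ord_ED_i=0$ for all prime divisors $E$ of $V$. Since $D_i$ is free, $\ord_{E_\delta}D_i$ is the maximum of $\delta$ on its sections. Let $h_i$ be a section attaining this maximum. The sections do not all lie in $\C[z]$, so $\delta(h_i)>0$. At the two ends we can take
\[h_0=x=\frac{\Delta-y^2}{q},\qquad h_{l+1}=x\circ f_q=\frac{\Delta-(y+q\Delta)^2}{q}.\]
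Then $\beta(h_0)=2$ and $\beta(h_{l+1})=-2$.

Choose $i$ such that $b=\beta(h_i)>0$ and $a=-\beta(h_{i+1})\ge0$. The polynomial $h=h_i^ah_{i+1}^b$ has $\beta(h)=0$ and $d=\delta(h)>0$. Let $H$ be $\frac2d(aD_i+bD_{i+1})$, pulled back to $X_i$. It is semiample, it is supported on $B_{X_i}$, and $\ord_{E_\delta}H=2$. Moreover $\ord_EH\ge-\frac2d\ord_Eh$ for every $E$. It remains to show that
\begin{equation}\label{eq:NF}
A(E)-\tfrac2d\ord_Eh\ge0\quad\text{for horizontal }E.
\end{equation}

Let $L\subset\CP^2_\kappa$ be the line at infinity and $C$ the closure of the divisor $h=0$. With $K_{\CP^2}=-3L$ we have $K_{\CP^2}+L+\frac2dC=\frac2d\dv h$. So \eqref{eq:NF} says that $(\CP^2_\kappa,L+\frac2dC)$ is lc, which can be checked over $\bar\kappa$.

As $\beta(h)=0$, every linear factor of $\bar h$ has multiplicity at most $d/2$. Let $C_0$ be the divisor $\bar h=0$. The pair $(\CP^2,L+\frac2dC_0)$ is lc: on the blow-up of the origin, its crepant pull-back has simple normal crossings and coefficients at most $1$. The divisors $C_\tau$ defined by $\tau^dh(y/\tau,\Delta/\tau)$ specialize to $C_0$. The log canonical threshold is lower semicontinuous in families \cite[\S9.5.D]{Laz}, so $(\CP^2,L+\frac2dC_\tau)$ is lc for general $\tau$. This pair is isomorphic to $(\CP^2,L+\frac2dC)$.
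\end{proof}

\begin{lem}\label{lem:vertical}
Let $s=z_i-c$ be a factor of $q$ of multiplicity $k\ge1$. There is a prime divisor $E_s$ such that $\ord_{E_s}$ restricts on $\kappa$ to a positive multiple of the $s$-adic valuation $\ord_s$, and such that every balanced divisor $H$ satisfies
\[A(E_s)+\ord_{E_s}H\le\Big(1-\frac k2\Big)\ord_{E_s}s.\]
\end{lem}

\begin{proof}
Let $v$ be the monomial valuation in $s,x,y$, over the field generated by the other $z_j$, with
\[v(s)=1/k,\qquad v(x)=-2,\qquad v(y)=-1/2.\]
There are a prime divisor $E_s$ and a rational number $\gamma>0$ with $\ord_{E_s}=\gamma v$. As $v$ is monomial, $A(E_s)=\gamma\,v(sxy)=\gamma(1/k-5/2)$. It suffices to show that $\ord_{E_s}H\le2\gamma$.

Using $y^2=\Delta-qx$, write a polynomial $u\neq0$ as a $\C[z]$-linear combination of monomials $x^ay^b\Delta^j$ with $b\le1$. Their highest parts $(-q)^{-a}y^{2a+b}\Delta^j$ are linearly independent over $\kappa$. So $\delta(u)$ is the maximum of $2a+b+j$ over the monomials that occur. On the other hand $v\ge0$ on $\C[z]$ and $v(\Delta)\ge-1$. Hence $-v(u)\le\delta(u)$.

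Choose $p>0$ such that $pH$ is free, and a section $u$ of $pH$ that generates it at the center of $E_s$. Then $\ord_{E_s}(pH)=-\gamma v(u)\le\gamma\delta(u)\le2p\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{th:high}}\label{ss:proofhigh}
Both assertions follow from the next proposition, which we prove afterwards. It makes no assumption on the singularities of $X$.

\begin{prop}\label{prop:ext}
Let $H$ be a balanced divisor on a model $X$, and let $0\le\lambda<1/2$ be rational. There is a nonzero $g\in\C[z]$ such that every component $E$ of $B_X$ satisfies
\begin{equation}\label{eq:ext}
A(E)+\ord_EH+\ord_Eg+\lambda\ord_Eq+P(E)\ge0.
\end{equation}
\end{prop}

Take a chain that factorizes $f_q$, and let $X$ and $H$ be given by Lemma \ref{lem:wall}.

\subsubsection*{Assertion (1)}
Suppose that $(X,B_X)$ is lc and that $B_X$ has at most $N$ components. Fix $i$. The function $z_i$ has a pole along some component of $B_X$, and along each of the others at most one of the $N$ functions $z_i-j$ vanishes. So there is a factor $s_i=z_i-j_i$ of $q$ that vanishes along no component $E$ of $B_X$. For all such $E$ we then have $\ord_Es_i=-\max(0,-\ord_Ez_i)$.

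Apply the proposition with $\lambda=1/3$. The polynomial $g_1=gq^{1/3}\in\C[z]$ is divisible by every $s_i$. Write $g_1=g_2\prod s_i^{k_i}$, with all $k_i\ge1$ and $g_2$ prime to the $s_i$. Then $\ord_Eg_2\ge\ord_Eg_1+P(E)$ for every component $E$ of $B_X$. By \eqref{eq:ext}, the $\Q$-Cartier divisor
\[R=K_X+B_X+H+\dv g_2\]
has nonnegative coefficients along $B_X$. As $g_2$ is a polynomial, $R$ is effective.

Now take $E=E_{s_1}$, so that $\ord_Eg_2=0$. By \eqref{eq:disc} and Lemma \ref{lem:vertical} with $k=3$,
\[0\le a(E;X,B_X)+\ord_ER=A(E)+\ord_EH<0,\]
a contradiction.

\subsubsection*{Assertion (2)}
Suppose that the chain is a sequence of links, and that $(X,\Theta)$ is lc with $\Theta\ge0$. Each component $E$ of $B_X$ is the whole boundary of some model. So $d_E=-\ord_E$ takes positive integer values on nonconstant polynomials. Let $\theta_E$ be the coefficient of $E$ in $\Theta$. By the proposition with $\lambda=2/5$, the coefficient of $E$ in $R=K_X+\Theta+H$ is at least
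\begin{equation}\label{eq:coef}
\theta_E-1+\tfrac25\,d_E(q)-\sum_id_E(z_i).
\end{equation}
Here $d_E(q)=3N\sum d_E(z_i)$ with $N\ge2$, so \eqref{eq:coef} is positive.

It follows that $R$ is effective and that its support contains $B_X$. The function $y$ is regular on $X\setminus B_X$ and has a pole along $E_\delta$, so the center of $E_\delta$ lies in $B_X$. Hence
\[0<a(E_\delta;X,\Theta)+\ord_{E_\delta}R=A(E_\delta)+\ord_{E_\delta}H=0,\]
a contradiction. \qed

\begin{proof}[Proof of Proposition \ref{prop:ext}]
We use the Kawamata--Viehweg theorem \cite[Theorem 9.1.18]{Laz}: if $M$ is a nef and big $\Q$-divisor on a smooth projective variety, and its fractional part has simple normal crossing support, then $H^1(K+\lceil M\rceil)=0$.

Choose a smooth model $W$ dominating $X$ and the standard $\CP^n$, such that $z$ defines a morphism $W\to(\CP^1)^m$, the divisors $E_\delta$ and $E_s$ for all factors $s$ of $q$ lie on $W$, and $B_W\cup\operatorname{Supp}(\dv q)$ has simple normal crossings. Let $H_\infty$ be the hyperplane at infinity. We omit pull-backs from the notation. For a small rational $\epsilon>0$, the divisor
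\[M=(1-\epsilon)H+\epsilon(n+1)H_\infty+\lambda\dv q\]
on $W$ is nef and big, and $\lceil M\rceil$ does not depend on $\epsilon$. Put
\[D=K_W+\lceil M\rceil+\sum_{E\subset W}P(E)\,E.\]
The last term is the sum of the polar divisors of the $z_i$. For a horizontal $E$ we have
\[A(E)+\ord_EM=(1-\epsilon)\big(A(E)+\ord_EH\big)+\epsilon\,a(E;\CP^n,0)>0.\]
So the horizontal coefficients of $D$ are nonnegative.

Let $F_i$ be a general fiber of $z_i:W\to\CP^1$. Put $W_0=W$ and $W_j=F_1\cap\dots\cap F_j$. By Bertini's theorem $W_j$ is smooth and transversal to the support of $M$. It maps birationally onto a linear subspace of $\CP^n$, so $M|_{W_j}$ is nef and big. For $0\le j<m$, adjunction gives
\[D|_{W_j}-W_{j+1}\sim K_{W_j}+\lceil M|_{W_j}\rceil+(F_{j+2}+\dots+F_m)|_{W_j}.\]
The $F_i$ are nef, so this divisor has no $H^1$. Therefore the restriction $H^0(W,D)\to H^0(W_m,D|_{W_m})$ is surjective. The general fiber $W_m$ meets only the horizontal components of $D$, so $D|_{W_m}$ is effective. Hence $D$ has a nonzero section $g$.

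The condition $\dv g+D\ge0$ means that
\[A(E)+\ord_EM+\ord_Eg+P(E)>0\]
for every prime divisor $E$ of $W$. Letting $\epsilon$ tend to $0$, we get \eqref{eq:ext} for all these $E$.

It remains to see that $g\in\C[z]$. The divisors of $V$ not contained in $\{q=0\}$ have coefficient $0$ in $D$, so $g\in\C[V][1/q]\subset\kappa[y,\Delta]$. For $E=E_\delta$, \eqref{eq:ext} reads $\delta(g)\le0$. So $g\in\kappa$, and thus $g\in\C[z][1/q]$. Finally, let $s$ be a factor of $q$ of multiplicity $k$. For $E=E_s$, \eqref{eq:ext} and Lemma \ref{lem:vertical} give
\[\ord_sg\ge-1+k\big(\tfrac12-\lambda\big)>-1.\]
So $g$ is a polynomial.
\end{proof}

\section{Comments and complements}\label{sec:comments}

\subsection{A construction of links}
The links that we need come from the usual description of a two-ray game as a variation of quotients. Let $T=(\C^*)^2$ act diagonally on the affine space with coordinates $u_1,\dots,u_p,t_0,t_1$. Give $t_0$ and $t_1$ the weights $(1,0)$ and $(0,1)$, and give $u_j$ a weight $(a_j,b_j)$ with $a_j,b_j>0$.

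\begin{lem}\label{lem:game}
Let $\hat Z$ be a normal $T$-invariant closed subvariety on which $t_0$ and $t_1$ cut out distinct prime divisors, and suppose that $(\hat Z,\{t_0t_1=0\})$ is lc. Suppose that $V=\hat Z\cap\{t_0=t_1=1\}$ is an affine space. Then the closures of $V$ in $\CP(a_1,\dots,a_p,1)$ and in $\CP(b_1,\dots,b_p,1)$ are joined by a link of lc compactifications.
\end{lem}

\begin{proof}
For $\chi\in\Z_{>0}^2$ let $Z_\chi=\Proj\bigoplus_j\C[\hat Z]_{j\chi}$. This is a normal projective variety containing $V=\{t_0t_1\ne0\}/T$. Its boundary components come from $\{t_0=0\}$ and $\{t_1=0\}$. The rays through the weights cut the quadrant into chambers. Inside a chamber $Z_\chi$ is constant, and the quotients for two adjacent chambers map to the quotient for their common wall.

If $\chi$ is inside a chamber, all semistable points have finite stabilizers. By Luna's slice theorem, $(Z_\chi,B_{Z_\chi})$ is then \'etale locally the quotient of an lc pair with reduced boundary by a finite group acting freely off the boundary. Such a quotient is lc \cite[Proposition 5.20]{KM}.

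For the chamber next to $(0,1)$, the semistable locus is given by $t_1\ne0$ and $(u,t_0)\ne0$. Setting $t_1=1$, we see that the quotient is the closure of $V$ in $\CP(a_1,\dots,a_p,1)$, with irreducible boundary. The other extreme chamber is symmetric.
\end{proof}

Taking for $\hat Z$ the whole space, we see that any two weighted projective compactifications of $\C^n$, in the same coordinates, are joined by a link.

\subsection{A filtration of the automorphism group}
Let $\mathcal G_N\subset\Aut(\C^n)$ be the set of automorphisms that are factorized by a chain of lc models with at most $N$ boundary components. Chains can be reversed, concatenated and transported by automorphisms, so $\mathcal G_N$ is a subgroup. For $n=2$ we have $\mathcal G_2=\Aut(\C^2)$ by \cite{DL1}.

\begin{cor}
For $n\ge3$, the group $\Aut(\C^n)$ is the increasing union of the proper subgroups $\mathcal G_N$, and $\mathcal G_2$ contains all tame automorphisms.
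\end{cor}

\begin{proof}
A common log resolution $\CP^n\leftarrow W\to\CP^n$ is a chain of lc models, so the union is the whole group. Each $\mathcal G_N$ is proper by Theorem \ref{th:high}. Affine automorphisms are biregular on $\CP^n$. An elementary automorphism $x\mapsto x+u(y,z)$ is biregular on $\CP(d,1,\dots,1)$ for large $d$, and this compactification is joined to $\CP^n$ by a link.
\end{proof}

In particular the automorphisms of Theorem \ref{th:high} with $N\ge2$ are wild; see \cite{Kur} for the history of this question. This is compatible with the fact that $f_q$ becomes tame after adding a variable \cite{Sm}. Indeed, our proof needs $q$ to involve every $z_i$, in order to absorb the term $P(E)$.

Two questions are left open. We do not know whether every automorphism of $\C^n$ is factorized by links between arbitrary normal compactifications. Nor do we know whether a bounded number of boundary components suffices when only $X$, and not the pair $(X,B_X)$, is required to be lc.

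\section{Examples}\label{sec:ex}

\subsection{The two-dimensional torus}\label{ex:torus}
Let $V=(\C^*)^2$ and $S=\CP^2$, with the coordinate triangle as boundary. We claim that there is no nontrivial link $S\leftarrow Z\to S_1$ with $Z$ dlt. Let $F$ be the exceptional curve of $Z\to S$.

If $F$ lies over a smooth point of the triangle, the line through that point has $\nu\ge3$ on $Z$, so it is $K+B$ positive by \eqref{eq:adj}. The other two lines have self-intersection $1$. If $F$ lies over a vertex, then $\nu(F)\ge2$, and \eqref{eq:adj} shows that $Z$ is smooth along $F$. So $Z\to S$ is the ordinary blow-up, and the lines have self-intersections $0,0,1$. In both cases $Z$ has no other elementary contraction.

The automorphism $(x,y)\mapsto(1/x,1/y)$ of $V$ is not biregular on $S$. So Theorem \ref{th:surf} becomes false for $r=3$ if lc is replaced by dlt throughout.

\subsection{Automorphisms of Nagata type}
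We prove Theorem \ref{th:sharp}. Let $n=3$ and $k=\deg q$.

Suppose that $k\ge3$ and that $f_q$ is factorized by links of lc models. We repeat the proof of assertion (2) in \S\ref{ss:proofhigh}, with $\Theta=B_X$. The number \eqref{eq:coef} is now $(2k/5-1)\,d_E(z)>0$, and we reach the same contradiction.

Suppose that $k\le2$. Put $\tilde q(z,t)=t^kq(z/t)$, and let $c$ be the leading coefficient of $q$. Treating $\Delta$ as a variable, consider
\[\hat Z=\{\tilde q(z,t_0t_1)\,x+y^2=t_1^{2k+1}\Delta\}\subset\C^6.\]
This hypersurface is $T$-invariant for the weights
\[\begin{array}{cccccc}
x&y&z&\Delta&t_0&t_1\\ \hline
4-k&2&1&4&1&0\\
k+2&k+1&1&1&0&1
\end{array}\]
and its slice $t_0=t_1=1$ is $V=\C^3$. The divisors $\{t_0=0\}$ and $\{t_1=0\}$ are reduced and irreducible, and their complement $V\times T$ is smooth. So $\hat Z$ is smooth in codimension one, hence normal. The divisor
\[\hat Z_0=\{t_0=0\}=\{cz^kx+y^2=t_1^{2k+1}\Delta\}\]
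is also normal, since it is smooth outside $\{y=z=t_1=0\}$.

To see that $(\hat Z,\{t_0t_1=0\})$ is lc we use inversion of adjunction \cite{Kaw}: a pair $(X,D+\Theta)$, with $D$ reduced and $\Theta\ge0$ having no component in common with $D$, is lc near $D$ if and only if the normalization of $D$ with its different is lc. The divisor $t_1=0$ on $\hat Z_0$ is the product of a line with the surface $cz^kx+y^2=0$. For $k=0,1,2$ this surface is a plane, a quadratic cone and a pinch point, so it is semi log canonical. Applying inversion of adjunction first on $\hat Z_0$ and then on $\hat Z$, we find that our pair is lc near the origin. Every nonempty closed $T$-invariant set contains the origin, so the pair is lc everywhere.

By Lemma \ref{lem:game}, there is a link of lc compactifications from $\CP(4-k,2,1,1)$ to
\[X=\{\tilde q(z,t)\,x+y^2=t^{2k+1}\Delta\}\subset\CP(k+2,k+1,1,1,1).\]
The map $f_q$ extends to the biregular automorphism
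\[(x,y,z,\Delta,t)\mapsto(x-2y\Delta-\tilde q\Delta^2,\ y+\tilde q\Delta,\ z,\ \Delta,\ t)\]
of $X$. It is therefore factorized by the four links
\[\CP^3\longleftrightarrow\CP(4-k,2,1,1)\longleftrightarrow X\longleftrightarrow\CP(4-k,2,1,1)\longleftrightarrow\CP^3,\]
where the last two are the first two, reversed and transported by $f_q$. \qed

\begin{thebibliography}{GHK}

\bibitem[BM]{BM} A. Bruno and K. Matsuki, \emph{Log Sarkisov program}, Internat. J. Math. 8 (1997), 451--494.

\bibitem[Cor]{Cor} A. Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. 4 (1995), 223--254.

\bibitem[DL1]{DL1} A. Dubouloz and S. Lamy, \emph{Variations on log Sarkisov program for surfaces}, arXiv:0802.2441.

\bibitem[DL2]{DL2} A. Dubouloz and S. Lamy, \emph{Automorphisms of open surfaces with irreducible boundary}, Osaka J. Math. 52 (2015), 747--791.

\bibitem[FKZ]{FKZ} H. Flenner, S. Kaliman and M. Zaidenberg, \emph{Birational transformations of weighted graphs}, arXiv:math/0511063.

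\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015), 65--168.

\bibitem[HM]{HM} C. Hacon and J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013), 389--405.

\bibitem[Kaw]{Kaw} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007), 129--133.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kur]{Kur} S. Kuroda, \emph{Nagata's conjecture on a polynomial automorphism in positive characteristic}, arXiv:2609.14611.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Mat]{Mat} K. Matsuki, \emph{Introduction to the Mori program}, Springer, 2002.

\bibitem[Miy]{Miy} K. Miyamoto, \emph{The Sarkisov program on log surfaces}, arXiv:1910.07025.

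\bibitem[Pol]{Pol} Yu. M. Polyakova, \emph{A family of categories of log terminal pairs and automorphisms of surfaces}, Izv. Math. 74 (2010).

\bibitem[SU]{SU} I. Shestakov and U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. 17 (2004), 197--227.

\bibitem[Sm]{Sm} M. K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra 58 (1989), 209--212.

\end{thebibliography}

\end{document}
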